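# The sharp integrability of the negative part of a potential for absolutely continuous spectrum under the weighted $L^1$ condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the operator $-\Delta+V$ in $\mathbb R^d$, $d\ge3$, where $V$ is real, bounded, and integrable with the weight $(1+|x|)^{1-d}$. For such potentials vanishing at infinity, Laptev, Naboko and Safronov showed that the absolutely continuous spectrum covers the positive half-line if the negative part $V_-$ lies in $L^{(d+1)/2}$. We prove that the best exponent is $d$. If $V_-\in L^d$, the absolutely continuous spectrum has infinite multiplicity at almost every positive energy. On the other hand, it can be empty when $V_-\in L^p$ for all $p>d$. The positive result holds under a weaker weighted condition, which includes the endpoint of the Cook–Kuroda condition and all bounded potentials in the Lorentz space $L^{d,2}$.

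**Keywords:** Schrödinger operators, absolutely continuous spectrum, Agmon estimates, optimal transport, point interactions.

## 1. Introduction

Whether waves can escape through an inhomogeneous medium is a basic question in quantum mechanics and in acoustics. We are interested in media that are weak on average along the rays going to infinity, without any smoothness or oscillation. The model is the self-adjoint operator
$$H=-\Delta+V\quad\text{in }L^2(\mathbb R^d),\qquad d\ge3,$$
where $V$ is real, measurable and bounded. We write $V_-=\max\{-V,0\}$.

**Definition 1.1.** We use the following terminology.

1. $V$ satisfies the *weighted $L^1$ condition* if
$$\int_{\mathbb R^d}\frac{|V(x)|}{(1+|x|)^{d-1}}\,dx<\infty. \tag{1.1}$$
2. $V$ satisfies the *relaxed condition* if
$$\int_{\mathbb R^d}\frac{\min\{|V(x)|,\ |x|V(x)^2\}}{(1+|x|)^{d-1}}\,dx<\infty. \tag{1.2}$$
3. $H$ has *full absolutely continuous spectrum* if its absolutely continuous (a.c.) part has infinite multiplicity at almost every $E>0$.

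Our results are collected in the following theorem.

**Theorem 1.2.** *Let $d\ge3$.*

1. *If $V$ satisfies (1.2) and $V_-\in L^d(\mathbb R^d)$, then $H$ has full a.c. spectrum.*
2. *Let $\varpi:[0,\infty)\to(0,\infty)$ tend to infinity. There is a smooth $V$, vanishing at infinity and satisfying (1.1), such that*
$$V(x)\ge-\frac{\varpi(|x|)}{1+|x|}$$
*and $H$ has no a.c. spectrum.*

*Consequently, for $1\le p\le\infty$, the conditions (1.1) and $V_-\in L^p$ guarantee the presence of a.c. spectrum if and only if $p\le d$.*

The last assertion follows from the boundedness of $V$ and the choice $\varpi(r)=\log(2+r)$.

**Remark 1.3.** Cook's method gives wave operators, and hence full a.c. spectrum, under Kuroda's condition $\int V^2(1+|x|)^{2-d+\epsilon}dx<\infty$ with $\epsilon>0$, see [13, 16]. Condition (1.2) contains the case $\epsilon=0$. This endpoint is therefore admissible whenever $V_-\in L^d$, for instance when $V\ge0$.

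Part (1) also applies to every bounded $V\in L^{d,2}$. Indeed, $V^2\in L^{d/2,1}$, $|x|^{2-d}\in L^{d/(d-2),\infty}$ and $L^{d,2}\subset L^d$. In this scale Cook's argument requires $L^{d,1}$.

In one dimension, square integrable potentials preserve the a.c. spectrum [6]. Simon conjectured that in higher dimensions it is enough to have (1.1) with $V^2$ in place of $|V|$, see [20, Problem 8]. Becker and Yang [3] have recently disproved this by means of annular blocks of lenses. This leaves the question of which integral conditions are sufficient.

The closest positive result is due to Laptev, Naboko and Safronov [14]. For potentials vanishing at infinity, they obtain a.c. spectrum on the whole positive half-line from (1.1) and $V_-\in L^{(d+1)/2}$. The exponent comes from the Lieb–Thirring bound for the sum $\sum|\lambda_j|^{1/2}$ over the negative eigenvalues, which enters their trace inequality. The same exponent governs the $L^p$ scattering theory of [10], and conditions on the negative eigenvalues also underlie [17].

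For $V\ge0$, Denisov and Kupin [9] replaced (1.1) by integrability along the paths of a diffusion. Denisov [8] extended this, in $\mathbb R^3$, to potentials of either sign for almost every coupling constant. He remarked that the exceptional set of couplings might be unnecessary.

Compared with these works, part (1) covers the whole range $(d+1)/2<p\le d$, at every coupling constant and with infinite multiplicity. It uses no information on the negative eigenvalues. Part (2) shows that the range cannot be enlarged and that the exceptional set in [8] can be nonempty. Like [3], it uses focusing layers placed on large annuli. An ordinary lens, however, contributes an amount of order one to (1.1), so a different focusing element is needed. The case $d=2$ is not treated here.

Section 2 outlines the argument. Section 3 proves Theorem 1.2, using four auxiliary results that are established in Section 4.

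## 2. A short description of the proof

For part (1) we study the far-field amplitude of $(H+\kappa^2)^{-1}f$ as an analytic function of $\kappa$, as in [7, 9]. The difficulty is that $V_-$ can make this amplitude grow without bound for complex $\kappa$. We renormalize it by the factor $e^{-\psi/(4\kappa)}$, where $\psi$ is real, depends on the direction, and solves a viscous Hamilton–Jacobi equation. This factor has modulus one on the spectrum.

An identity of Agmon type [1] shows that a single $\psi$ controls the amplitude for all $\kappa$ with $\operatorname{Re}\kappa>0$ and $|\kappa|>1$. It remains to check that the renormalized amplitude does not tend to zero. This reduces to an upper bound for the spherical mean of $\psi$, which follows by duality from the inequality
$$\int_{\mathbb S^{d-1}}\big(\rho^{\frac d{d-1}}-1\big)\le\frac1{d-1}\,W_2(\rho,1)\Big(\int_{\mathbb S^{d-1}}\frac{|\nabla\rho|^2}{\rho}\Big)^{1/2}$$
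for probability densities $\rho$. Here $W_2$ is the Wasserstein distance. This is a dimensional form of the HWI inequality [15]; related interpolation inequalities appear in [4]. The exponent $d$ in the theorem is the conjugate of $d/(d-1)$.

For part (2) we construct almost perfectly reflecting spherical screens. A screen consists of thin attractive wires pointing in the radial direction and, on each wire, a small mirror. In a cross-section, a wire approximates a two-dimensional point interaction [2]. As in the weak coupling phenomenon [18], a well of relative radius $\varepsilon$ has an effect of order one although its integral is only $O(1/|\log\varepsilon|)$.

By changing the strength of the wire slowly, we move the wave adiabatically [11] onto the mirror. The logarithm makes the contribution to (1.1) as small as we wish. The reflection concentrates the spectral measure on a set of small Lebesgue measure. Repeating the construction at larger and larger radii, in the spirit of [19], removes the a.c. spectrum.

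## 3. Proof of Theorem 1.2

### 3.1. Notation and reductions

Let $d\omega$ be the uniform probability measure on $\mathbb S=\mathbb S^{d-1}$. We normalize Lebesgue measure so that $dx=r^{d-1}dr\,d\omega$. Inner products are linear in the first argument.

On $Z=(1,R)\times\mathbb S$ we use the measure $dr\,d\omega$ and the gradient $\nabla=(\partial_r,r^{-1}\nabla_\omega)$. The divergence is the negative adjoint of $\nabla$ for this measure, and
$$L=\operatorname{div}\nabla=\partial_r^2+r^{-2}\Delta_\omega .$$
The unitary map $u\mapsto r^{(d-1)/2}u$ turns $-\Delta$ into $-L+c_dr^{-2}$, where $c_d=(d-1)(d-3)/4\ge0$.

In Sections 3.1–3.5, $V$ satisfies the assumptions of part (1). They are invariant under dilations, so it is enough to treat the energies $E>1$. A number $\epsilon_0=\epsilon_0(d)\in(0,1/16]$ will be fixed in Proposition 3.2. We may assume that
$$V\ge-\epsilon_0\ \text{ everywhere},\qquad V=0\ \text{ for }|x|\le1/\epsilon_0. \tag{3.1}$$

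Indeed, let $V'$ be obtained by setting $V$ equal to zero where (3.1) fails, and let $H'=-\Delta+V'$. Then $V-V'\in L^1\cap L^\infty$. By the Gaussian bound for the heat kernels, $|V-V'|^{1/2}e^{-H}$ and $|V-V'|^{1/2}e^{-H'}$ are Hilbert–Schmidt. Birman's theorem [16, Theorem XI.10] shows that the a.c. parts of $H$ and $H'$ are unitarily equivalent.

For $r\ge1$ put
$$P=\min\{V,1/r\}-\epsilon_0r^{-3/2}.$$
Then $|P|\le2\epsilon_0$ and $V-P\ge\epsilon_0r^{-3/2}$. Moreover,
$$\int_1^\infty\!\!\int_{\mathbb S}\big(V-P+rP^2+r^{d-1}|P|^d\big)\,d\omega\,dr<\infty. \tag{3.2}$$
This follows from (1.2) on the set $\{V\ge-1/r\}$ and from $V_-\in L^d$ on its complement. Constants denoted by $C$ never depend on $R$.

### 3.2. The weight

**Lemma 3.1.** *Let $\rho\in C^1(\overline Z)$ be positive and let $J$ be a continuous vector field on $\overline Z$. Suppose that $\Sigma=\rho\,e_r+J$ is divergence free and that its radial component $\Sigma_r$ equals $1$ at $r=R$. Then*
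$$\int_Z|P|\,|\rho-1|\le C_d\,\epsilon_0\int_Z\frac{|J|^2+|\nabla\rho|^2}{\rho}+C,$$
*where $C_d$ depends only on $d$, and $C$ is independent of $R$, $\rho$ and $J$.*

The proof is given in Section 4.1. In Section 4.2 we deduce from it the following proposition.

**Proposition 3.2.** *If $\epsilon_0$ is small enough, then for every $R>2$ there is a real function $\psi=\psi^R\in C^1(\overline Z)\cap H^2(Z)$ such that*
$$L\psi+|\nabla\psi|^2-2\psi_r=4P,\qquad \psi_r|_{r=R}=0,\qquad|\psi|\le r-1, \tag{3.3}$$
$$\int_{\mathbb S}\psi(R,\omega)\,d\omega\le-2\int_ZP+C. \tag{3.4}$$

In particular, $\psi=0$ and $|\psi_r|\le1$ at $r=1$.

### 3.3. The weighted estimate at complex frequencies

Let $\Pi=\{\kappa=\gamma+ik:\ \gamma>0,\ |\kappa|>1\}$. For $\kappa\in\Pi$ and $F\in L^2(B_R)$ consider the problem
$$(-\Delta+V+\kappa^2)u=F\ \text{ in }B_R,\qquad\partial_ru+\Big(\kappa+\frac{d-1}{2R}\Big)u=0\ \text{ on }\partial B_R. \tag{3.5}$$
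Let $S$ be a real Lipschitz function and put $z=e^{\gamma S}u$. Then
$$\nabla u\cdot\nabla(e^{2\gamma S}\bar u)=|\nabla z|^2-\gamma^2|\nabla S|^2|z|^2+2i\gamma\nabla S\cdot\operatorname{Im}(\bar z\nabla z).$$
We multiply (3.5) by $\bar\kappa e^{2\gamma S}\bar u$, integrate, and take real parts. This gives
$$\operatorname{Re}\Big(\bar\kappa\int_{B_R}e^{2\gamma S}F\bar u\Big)=|\kappa|^2\int_{\partial B_R}|z|^2+\gamma\,\mathcal B, \tag{3.6}$$
where
$$\mathcal B=\int_{B_R}\Big(|\nabla z+ikz\nabla S|^2+\big(V+|\kappa|^2(1-|\nabla S|^2)\big)|z|^2\Big)+\frac{d-1}{2R}\int_{\partial B_R}|z|^2 .$$

Take first $S=0$. By (3.1) and (3.6), $\|u\|_{H^1(B_R)}\le C\|F\|$, locally uniformly in $\kappa\in\Pi$. By the Fredholm alternative, (3.5) has a unique solution $u_R$, and it is analytic in $\kappa$. If $F$ is fixed and compactly supported, this bound and interior regularity give
$$u_R\to(H+\kappa^2)^{-1}F\quad\text{in }H^1_{\rm loc}\quad\text{as }R\to\infty. \tag{3.7}$$

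From now on we take
$$S=0\ \text{ for }r\le1,\qquad S=r-1-\frac{\psi}{4|\kappa|^2}\ \text{ for }1\le r\le R,$$
so that $|S|\le2r$. The *renormalized amplitude* is
$$(A_R(\kappa)F)(\omega)=R^{\frac{d-1}2}\exp\Big(\kappa(R-1)-\frac{\psi(R,\omega)}{4\kappa}\Big)u_R(R\omega).$$
It is analytic in $\kappa$, and $\|A_R(\kappa)F\|_{L^2(\mathbb S)}^2=\int_{\partial B_R}|z|^2$.

**Lemma 3.3.** *Put $w=r^{(d-1)/2}e^{\gamma S}|u_R|$ and $\mathcal Q(w)=\int_Z\big(|\nabla w|^2+|\nabla\psi|^2w^2+r^{-3/2}w^2\big)$. Then*
$$|\kappa|^2\|A_R(\kappa)F\|^2+\epsilon_0\gamma\,\mathcal Q(w)\le\operatorname{Re}\Big(\bar\kappa\int_{B_R}e^{2\gamma S}F\bar u_R\Big). \tag{3.8}$$

*Proof.* We show that $\mathcal B\ge\epsilon_0\mathcal Q(w)$. The contribution of $B_1$ is nonnegative. Outside $B_1$ we use the diamagnetic inequality $|\nabla z+ikz\nabla S|\ge|\nabla|z||$ and the identity
$$\int_{B_R\setminus B_1}|\nabla|z||^2+\frac{d-1}{2R}\int_{\partial B_R}|z|^2=\int_Z\big(|\nabla w|^2+c_dr^{-2}w^2\big)+\frac{d-1}2\int_{r=1}w^2 .$$
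By (3.3),
$$V+|\kappa|^2(1-|\nabla S|^2)=V+\tfrac12\psi_r-\frac{|\nabla\psi|^2}{16|\kappa|^2}\ge\epsilon_0r^{-3/2}+\tfrac14L\psi+\tfrac3{16}|\nabla\psi|^2 .$$
Finally,
$$\tfrac14\int_Zw^2L\psi=-\tfrac12\int_Zw\nabla w\cdot\nabla\psi-\tfrac14\int_{r=1}\psi_rw^2\ge-\int_Z\big(\tfrac12|\nabla w|^2+\tfrac18|\nabla\psi|^2w^2\big)-\tfrac14\int_{r=1}w^2 .$$
Adding these relations proves the claim. ∎

### 3.4. The limiting amplitude

By (3.8), the restriction of $A_R(\kappa)$ to $L^2(B_\ell)$ is bounded uniformly in $R$, for each $\ell$ and locally uniformly in $\kappa$. By Montel's theorem there is a sequence $R\to\infty$ along which $A_R(\kappa)f$ converges weakly in $L^2(\mathbb S)$, for every $\kappa\in\Pi$ and every compactly supported $f\in L^2$. The limit $A(\kappa)f$ is linear in $f$ and analytic in $\kappa$.

For $\gamma\le1$ we have $|e^{2\gamma S}-1|\le C_f\gamma$ on the support of $f$. Hence (3.7) and (3.8) give
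$$|\kappa|^2\|A(\kappa)f\|^2\le\operatorname{Re}\big(\bar\kappa\langle f,u\rangle\big)+C_f\,\gamma|\kappa|\,\|u\|,\qquad u=(H+\kappa^2)^{-1}f. \tag{3.9}$$

**Lemma 3.4.** *The range of $A(2)$ is infinite dimensional.*

*Proof.* Let $f_0$ be the indicator function of $B_1$, and let $u_R$ solve (3.5) with $\kappa=2$ and $F=f_0$. By the maximum principle, $u_R>0$. On $\partial B_1$ we have $u_R\ge1/C$, by comparison with the Dirichlet problem in $B_2$. We also have $u_R+|\nabla u_R|\le C$ there, by interior estimates.

The function $h_0=r^{(d-1)/2}e^{2(r-1)}u_R$ satisfies $\partial_rh_0=0$ at $r=R$ and
$$(L-4\partial_r)\log h_0=V+c_dr^{-2}-|\nabla\log h_0|^2\quad\text{in }Z.$$
Integration over $Z$ gives $\int_{r=R}\log h_0\ge-\frac14\int_ZV-C$. Together with (3.4) and (3.2), this yields
$$\int_{\mathbb S}\log\big(A_R(2)f_0\big)=\int_{r=R}\Big(\log h_0-\frac\psi8\Big)\ge-\frac14\int_Z(V-P)-C\ge-C.$$
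The integral of the logarithm is weakly upper semicontinuous on the nonnegative functions in $L^2(\mathbb S)$. Therefore $A(2)f_0>0$ almost everywhere.

It now suffices to show that $Y\,A(2)f_0$ lies in the closure of the range for every $Y\in C^\infty(\mathbb S)$. Let $\ell\ge2$, and let $\chi_\ell(r)$ be smooth, equal to $0$ for $r\le\ell$ and to $1$ for $r\ge\ell+1$, with values in $[0,1]$. The function $\chi_\ell Yu_R$ solves (3.5) with right-hand side $f_R+F_R$, where
$$f_R=-Y[\Delta,\chi_\ell]u_R,\qquad F_R=-\chi_\ell\,r^{-2}\big(u_R\Delta_\omega Y+2\nabla_\omega Y\cdot\nabla_\omega u_R\big).$$
Thus $A_R(2)(f_R+F_R)=Y\,A_R(2)f_0$. By (3.7), $f_R$ converges in $L^2(B_{\ell+1})$ to some $f^\ell$.

Let $w$ and $w'$ be the functions of Lemma 3.3 for the sources $f_0$ and $F_R$. By (3.8), $\mathcal Q(w)\le C$. The function $G=r^{(d-1)/2}e^{2S}|F_R|$ vanishes for $r<\ell$ and satisfies
$$G\le C_Y\,r^{-1}\big(r^{-1}w+|\nabla w|+|\nabla\psi|w\big).$$
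Hence $\|r^{3/4}G\|_{L^2(Z)}\le C_Y\ell^{-1/4}$. Applying (3.8) to $F_R$, we get
$$4\|A_R(2)F_R\|^2+2\epsilon_0\mathcal Q(w')\le2\int_ZGw'\le C_Y\ell^{-1/4}\mathcal Q(w')^{1/2}.$$
So $\|A_R(2)F_R\|\le C_Y\ell^{-1/4}$. In the limit, $\|A(2)f^\ell-Y\,A(2)f_0\|\le C_Y\ell^{-1/4}$, and $\ell$ is arbitrary. ∎

### 3.5. End of the proof of part (1)

Given $N$, choose compactly supported $f_1,\dots,f_N$ such that the functions $A(2)f_i$ are linearly independent. The function
$$D(\kappa)=\det\big[\langle A(\kappa)f_i,A(2)f_j\rangle\big]_{i,j=1}^N$$
is analytic in $\Pi$, and $D(2)\neq0$.

Let $\mu'(E)$ be the density of the a.c. part of the matrix spectral measure of $f_1,\dots,f_N$. For almost every $E>1$, the matrix $\langle(H+\kappa^2)^{-1}f_i,f_j\rangle$ has a finite nontangential limit as $\kappa\to i\sqrt E$, with imaginary part $-\pi\mu'(E)$. Fix such an $E$.

Let $f$ lie in the span of the $f_i$. Since $2\gamma|k|\,\|u\|^2=|\operatorname{Im}\langle f,u\rangle|$, the last term of (3.9) tends to zero. In particular, $A(\kappa)f$ stays bounded.

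Suppose that $\mu'(E)$ is singular. Then $\langle f,u\rangle$ has a real limit for some nontrivial combination $f$. By (3.9), $A(\kappa)f\to0$, and so $D(\kappa)\to0$.

By the Luzin–Privalov theorem [12], a nonzero analytic function can have nontangential limit zero only on a null set. Hence $\mu'(E)$ has rank $N$ for almost every $E>1$. Since $N$ is arbitrary, part (1) is proved. ∎

### 3.6. Mirrors and wires

We turn to part (2). Let $I\subset(0,\infty)$ be a compact interval. For a real $v\in C_c^\infty(\mathbb R)$, let $p_k$ be the solution of $-p''+vp=k^2p$ that equals $e^{ikr}+\mathsf r(k)e^{-ikr}$ to the left of the support of $v$ and $\mathsf t(k)e^{ikr}$ to the right of it. Recall that $|\mathsf r|^2+|\mathsf t|^2=1$.

**Lemma 3.5.** *For every $\eta>0$ there is $v\in C_c^\infty(\mathbb R)$ with $0\le v\le\eta$ and $\int_I|\mathsf t|^2dk<\eta$.*

The proof is given in Section 4.3.

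Let $\mathbb T=\mathbb R^2/\mathbb Z^2$. For each $T\ge1$ fix $\lambda\in C_c^\infty(-1,1)$ with $0\le\lambda\le T$ and $\lambda=T$ near $0$.

**Lemma 3.6.** *For $0<\varepsilon<1/4$ there are real smooth functions $q,\phi,\xi$ of $(s,y)\in\mathbb R\times\mathbb T$ such that*
$$(-\Delta_y+q+\lambda(s))\phi=0,\qquad(-\Delta_y+q+\lambda(s))\xi=2\partial_s\phi. \tag{3.10}$$
*For $|s|\ge1$ we have $(q,\phi,\xi)=(0,1,0)$. Near $s=0$, $\phi$ is independent of $s$ and $\xi=0$. Moreover, for all $s$ and all $\delta>0$,*
$$\|q(s)\|_{L^1(\mathbb T)}\le\frac{C_T}{|\log\varepsilon|},\qquad\|\partial_s\xi(s)\|_{L^2(\mathbb T)}\le C_T,\qquad\limsup_{\varepsilon\to0}\|\phi(0)\|_{L^2(|y|>\delta)}\le\frac{C_\delta}{\sqrt T}. \tag{3.11}$$
*The constant $C_T$ depends only on $T$, and $C_\delta$ only on $\delta$.*

The proof is given in Section 4.4. For $\Lambda\ge1$ and $k\in I$ put
$$\Phi_k(s,y)=e^{i\Lambda\Theta(s)/(2k)}\Big(\phi+\frac{ik}\Lambda\xi\Big),\qquad\Theta(s)=\int_0^s\lambda .$$
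By (3.10),
$$\Big(-\frac{2ik}\Lambda\partial_s-\Delta_y+q\Big)\Phi_k=\frac{2k^2}{\Lambda^2}e^{i\Lambda\Theta/(2k)}\partial_s\xi. \tag{3.12}$$

### 3.7. The spherical screen

Given $\eta\in(0,1)$, we make the following choices, in this order.

1. Take $v$ from Lemma 3.5 and put $C_v=\max_{k\in I,\,j\le2}\|v\,\partial_k^jp_k\|_{L^2(\mathbb R)}$.
2. Take $\delta>0$ and a smooth $\chi:\mathbb T\to[0,1]$, equal to $1$ for $|y|\le\delta$, with $\|v\|_{L^1}\|\chi\|_{L^1}<\eta/2$.
3. Take $T$ with $C_vC_\delta T^{-1/2}<\eta$, and then $\Lambda\ge1$ with $C_T/\Lambda<\eta$.
4. Take $\varepsilon$ with $2\Lambda C_T/|\log\varepsilon|<\eta/2$ and $C_v\|(1-\chi)\phi(0)\|_{L^2}<\eta$.
5. Take $\alpha\in(0,1)$ with $\Lambda\alpha^2\sup_{k,s,y}|\nabla_y^2\Phi_k|<\eta$.
6. By Vitali's covering theorem, take finitely many disjoint open caps of radius at most $\alpha$ in $\mathbb S$, and smooth functions $\beta,\beta_1:\mathbb S\to[0,1]$ compactly supported in their union, with $\int(1-\beta)^2<\eta$ and $\beta_1=1$ on the support of $\beta$.

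On each cap let $y(\omega)=(\omega\cdot e_1,\omega\cdot e_2)$, where $e_1,e_2$ are orthonormal and orthogonal to the center of the cap. This uses $d\ge3$. We have
$$\nabla_\omega y_a\cdot\nabla_\omega y_b=\delta_{ab}-y_ay_b=\delta_{ab}+O(\alpha^2).$$

For large $R$ put
$$s(r)=3(1-R/r),\qquad\sigma=(3\Lambda R)^{-1/2}.$$
Then $\Lambda s'(r)=(\sigma r)^{-2}$, and $|s(r)|\le1$ exactly when $3R/4\le r\le3R/2$. The screen is the potential
$$U_R(r\omega)=\beta_1(\omega)\Big[(\sigma r)^{-2}\,q\big(s(r),y(\omega)/\sigma\big)+v(r-R)\,\chi\big(y(\omega)/\sigma\big)\Big].$$

If $G$ is continuous on $\mathbb T$, the mean of $G(y(\omega)/\sigma)$ over a cap tends to $\int_{\mathbb T}G$ as $R\to\infty$. This holds uniformly on compact families of functions $G$, and we use it without further comment. By choices 2 and 4, for all large $R$,
$$U_R\in C_c^\infty,\qquad|U_R|\le2\eta,\qquad\int|U_R|\,|x|^{1-d}dx<\eta,\qquad U_R\ge-\frac{\varpi(|x|)}{1+|x|}. \tag{3.13}$$
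The last inequality holds because $(U_R)_-=O(1/R)$ and $U_R$ is supported in $3R/4\le r\le3R/2$.

Fix a real $V_1\in C_c^\infty(\mathbb R^d)$. Let $H_1=-\Delta+V_1$ and $H_R=H_1+U_R$, and let $K_1$ and $K_R$ be the square roots of their positive parts. Since $H_R\to H_1$ in the strong resolvent sense,
$$F(K_R)\to F(K_1)\ \text{ strongly, for every }F\in C_c(0,\infty). \tag{3.14}$$

We identify $L^2(\mathbb R^d)$ with $L^2(dr\,d\omega)$ and recall the scattering theory of $H_1$, see [16]. There are unitary maps $\Omega_\pm$ from $L^2((0,\infty)\times\mathbb S)$ onto the positive spectral subspace of $H_1$ such that $K_1\Omega_\pm=\Omega_\pm k$ and
$$\Big\|\Omega_\pm(e^{\mp ik\tau}g)-\frac1{\sqrt{2\pi}}\int e^{\pm ik(r-\tau)}g(k,\omega)\,dk\Big\|\to0\quad\text{as }\tau\to+\infty. \tag{3.15}$$
They are the usual wave operators, composed with the Fourier transform in polar coordinates, with a constant phase and, for $\Omega_-$, with the antipodal map. Formula (3.15) follows from Cook's estimate and stationary phase. For each $k$, the operator $\Omega_+^*\Omega_-$ acts on $L^2(\mathbb S)$ as a constant multiple of the antipodal map plus a compact operator. In particular, each of these fibers has countable spectrum.

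Fix a smooth $F:(0,\infty)\to[0,1]$ with compact support and $F=1$ on $I$. Put $\nu=-\Lambda\Theta(-1)$ and
$$m_R(k)=F(k)^2\,\overline{\mathsf r(k)}\,e^{-2iRk-i\nu/k}.$$

**Proposition 3.7.** *Let $a\in C_c^\infty(\operatorname{int}I)$ and $Y\in C^\infty(\mathbb S)$. Then*
$$\limsup_{R\to\infty}\big\|m_R(K_R)\Omega_+(aY)-\Omega_-(aY)\big\|\le C\sqrt\eta,$$
*where $C$ depends only on $a$, $Y$, $I$ and $F$.*

*Proof.* Here $C$ denotes constants as in the statement, while $C'$ may also depend on $V_1$ and on choices 1–6. By choice 6, we may replace $Y$ by $\tilde Y=\beta Y$.

Let $\chi_0(r)$ be smooth, vanish on $B_1$ and on the support of $V_1$, and equal $1$ for large $r$. Define
$$\Psi_k=\chi_0\tilde Y\Big[p_k(r-R)\operatorname{Re}\Phi_k+k^{-1}p_k'(r-R)\operatorname{Im}\Phi_k\Big],$$
where $\Phi_k$ is evaluated at $(s(r),y(\omega)/\sigma)$. Let the support of $v$ lie in $[-b,b]$. For $|r-R|>b$, the bracket is obtained from $p_k(r-R)$ by multiplying $e^{ik(r-R)}$ by $\Phi_k$ and $e^{-ik(r-R)}$ by $\overline{\Phi_k}$. Put
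$$E_k=(H_R-k^2)\Psi_k,\qquad u(\tau)=\frac1{\sqrt{2\pi}}\int a(k)e^{-ik\tau}\Psi_k\,dk,\qquad E(\tau)=\frac1{\sqrt{2\pi}}\int a(k)e^{-ik\tau}E_k\,dk .$$
Then $(\partial_\tau^2+H_R)u=E$. We claim that, for every fixed $\tau_0\ge1$,
$$\limsup_{R\to\infty}\int_{|\tau|\le R-\tau_0}\|E(\tau)\|\,d\tau\le C\eta+C'/\tau_0. \tag{3.16}$$
We estimate $E$ separately in three regions.

*Outside the screen, where $|s(r)|\ge1$.* Here $\Phi_k$ is a phase independent of $(r,\omega)$. Thus $E_k$ is a sum of terms $e^{\pm ik(r-R)}$ times amplitudes that are $O(r^{-2})$, together with their $k$-derivatives. Integration by parts in $k$ gives
$$|E(\tau)|\le C'r^{-2}\big(1+\big||r-R|-|\tau|\big|\big)^{-4}.$$
The norm of this part is at most $C'(R-|\tau|)^{-2}$, and its integral is at most $C'/\tau_0$.

*Along the wires, where $|s(r)|\le1$ and $|r-R|>b$.* Direct differentiation gives
$$(H_R-k^2)\big(e^{ikr}\tilde Y\Phi_k\big)=\frac{e^{ikr}}{(\sigma r)^2}\Big[\tilde Y\Big(-\frac{2ik}\Lambda\partial_s-\Delta_y+q+\sum_{a,b}y_a(\omega)y_b(\omega)\,\partial_a\partial_b\Big)\Phi_k+o(1)\Big],$$
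uniformly as $R\to\infty$. We have $(\sigma r)^{-2}\le6\Lambda/R$. By (3.11), (3.12) and choices 3 and 5,
$$\|E_k(r,\cdot)\|_{L^2(\mathbb S)}\le C\eta/R\quad\text{for large }R.$$
By Plancherel's theorem in $\tau$, this part satisfies $\int\|E(\tau)\|^2d\tau\le C\eta^2/R$. By the Cauchy–Schwarz inequality, it contributes at most $C\eta$ to (3.16).

*At the mirrors, where $|r-R|\le b$.* Here $\Phi_k=e^{i\Lambda Ts(r)/(2k)}\phi(0)$. The functions $s$, $s'$, $s''$ and $(\sigma r)^{-2}$ are $O(1/R)$. Hence
$$E_k=-\tilde Y\,(1-\chi)\,\phi(0)\,(vp_k)(r-R)+O(1/R),$$
and this relation may be differentiated twice in $k$. Two integrations by parts and choice 4 give $\|E(\tau)\|\le(C\eta+o(1))(1+\tau^2)^{-1}$ for this part. This proves (3.16).

Now put $w(\tau)=\frac12F(K_R)\big(u+iK_R^{-1}\partial_\tau u\big)$. Then $w'=-iK_Rw+\frac i2F(K_R)K_R^{-1}E$, so
$$\limsup_{R\to\infty}\big\|w(R-\tau_0)-e^{-2i(R-\tau_0)K_R}w(\tau_0-R)\big\|\le C\eta+C'/\tau_0. \tag{3.17}$$

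Let $g_+=e^{-i\nu/(2k)}a\tilde Y$ and $g_-=\mathsf r\,e^{i\nu/(2k)}a\tilde Y$. Integration by parts in $k$ shows that, as $R\to\infty$,
$$u(\tau_0-R)=\frac{\chi_0}{\sqrt{2\pi}}\int e^{ik(r-\tau_0)}g_+\,dk+o(1),$$
$$u(R-\tau_0)=\frac{\chi_0}{\sqrt{2\pi}}\int e^{-ik(r-\tau_0)}g_-\,dk+u_{\rm tr}+o(1).$$
Here $u_{\rm tr}$ is the transmitted wave in $r\ge3R/2$, and $\|u_{\rm tr}\|\le\|\mathsf ta\|\,\|Y\|\le C\sqrt\eta$. The same formulas hold for $i\partial_\tau u$, with $ka$ in place of $a$. By (3.14) and (3.15),
$$w(\tau_0-R)=\Omega_+(e^{-ik\tau_0}g_+)+o(1),\qquad w(R-\tau_0)=\Omega_-(e^{ik\tau_0}g_-)+O(\sqrt\eta)+o(1),$$
where $o(1)$ now refers to the limit $R\to\infty$ followed by $\tau_0\to\infty$.

Insert these expressions in (3.17), and apply the contraction $\big(F\,\overline{\mathsf r}\,e^{-ik\tau_0-i\nu/(2k)}\big)(K_R)$. By (3.14), functions of $k$ that do not depend on $R$ can be moved through $\Omega_\pm$, with an error tending to zero. Letting $\tau_0\to\infty$, we obtain
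$$\limsup_{R\to\infty}\big\|\Omega_-(|\mathsf r|^2a\tilde Y)-m_R(K_R)\Omega_+(a\tilde Y)\big\|\le C\sqrt\eta.$$
Since $1-|\mathsf r|^2\le|\mathsf t|$, the proposition follows. ∎

### 3.8. End of the proof of part (2)

**Proposition 3.8.** *Let $V_1\in C_c^\infty$ be real, let $f\in L^2$, let $0\le\varphi\in C_c(\operatorname{int}I)$, and let $\eta_0,R_0>0$. There are a potential $U$, supported in $|x|>R_0$ and satisfying (3.13) with $\eta=\eta_0$, and a continuous $\theta:I\to[0,1]$ such that*
$$\int_I\theta\,dk<\eta_0,\qquad\big\langle(\varphi(1-\theta))(K)f,f\big\rangle<\eta_0, \tag{3.18}$$
*where $K$ is the square root of the positive part of $-\Delta+V_1+U$.*

*Proof.* The operator $\mathcal S=\Omega_-\Omega_+^*$ is unitary on $\mathcal K=\operatorname{Ran}1_I(K_1)$ and commutes with $K_1$. Let $\mu$ be the joint spectral measure of $(K_1,\mathcal S)$ for the vector $1_I(K_1)f$. It is a measure on $I\times\{|z|=1\}$.

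The fibers of $\mathcal S$ have countable spectrum, so $\mu$ is singular with respect to the product Lebesgue measure. Hence there is a continuous $\Gamma(k,z)$ with values in $[0,1]$ such that
$$\int\varphi\,(1-\Gamma)\,d\mu<\eta_0,\qquad\int_I\int_0^{2\pi}\Gamma(k,e^{it})\,\frac{dt}{2\pi}\,dk<\eta_0.$$
Extend it to $|z|\le1$ by $\Gamma(k,z)=|z|\,\Gamma(k,z/|z|)$.

Apply the construction of Section 3.7 with $\eta=1/j$. By the equidistribution of $e^{-2iRk}$, we have $\int_I\Gamma(k,m_R(k))\,dk<\eta_0$ for large $R$.

Fix a countable family of products $aY$ that is total in $L^2(I\times\mathbb S)$. Choose $R=R_j\ge j$ so large that the last inequality and (3.13) hold, and that the norm in Proposition 3.7 is at most $(C+1)j^{-1/2}$ for the first $j$ members of the family. Denote the resulting objects by $U_j$, $K^{(j)}$ and $m_j$.

The contractions $m_j(K^{(j)})$ converge strongly on $\mathcal K$ to the unitary $\mathcal S$. Their adjoints therefore converge strongly on $\mathcal K$ to $\mathcal S^*$. Also, (3.14) holds along this sequence. Approximating $\Gamma$ uniformly by polynomials in $k$, $z$ and $\bar z$, we find that $\theta_j(k)=\Gamma(k,m_j(k))$ satisfies
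$$\big\langle(\varphi(1-\theta_j))(K^{(j)})f,f\big\rangle\to\int\varphi\,(1-\Gamma)\,d\mu<\eta_0.$$
Take $U=U_j$ and $\theta=\theta_j$ with $j$ large. ∎

Choose a countable dense set of vectors $f\in L^2$. Choose also countably many nonnegative $\varphi\in C_c(0,\infty)$ whose positivity sets cover $(0,\infty)$, each with an interval $I$ as above. Let $(f_n,\varphi_n)$ list all the pairs $(f,\varphi)$, each infinitely often.

Starting from the zero potential, apply Proposition 3.8 successively, with $\eta_0=2^{-n}$ and with $V_1$ equal to the sum of the screens already constructed. This gives screens $U^{(n)}$ with disjoint supports, and functions $\theta_n$.

By strong resolvent convergence, the strict inequalities (3.18) of step $n$ persist under every further perturbation that is bounded by $1$ and supported far enough away. We place all later screens that far away.

By (3.13), $V=\sum_nU^{(n)}$ is smooth, vanishes at infinity, satisfies (1.1), and has the required lower bound. Let $\mu_f$ be the spectral measure of $f$ for $-\Delta+V$, written in the variable $k=\sqrt E>0$. Then
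$$\int\theta_n\,dk<2^{-n},\qquad\int\varphi_n(1-\theta_n)\,d\mu_{f_n}<2^{-n}.$$
Along the indices belonging to a fixed pair $(f,\varphi)$, we have $\theta_n\to0$ almost everywhere. By Fatou's lemma, $\int\varphi\,d\mu_f^{\rm ac}=0$. So there is no a.c. spectrum in $(0,\infty)$. The negative spectrum is discrete because $V$ vanishes at infinity. Part (2) is proved. ∎

## 4. Proofs of the auxiliary results

### 4.1. Proof of Lemma 3.1

Put $n=d-1$ and
$$e(r)=\int_{\mathbb S}\frac{|J|^2+|\nabla\rho|^2}\rho\,d\omega,\qquad B(r)=\int_r^R\frac{e(s)}{\sqrt{rs}}\,ds.$$
By Fubini's theorem, $\int_1^RB\le2\int_1^Re$.

Fix $r$. Let $M=\int_{\mathbb S}\rho(r,\cdot)$ and $\hat\rho=\rho(r,\cdot)/M$. The flux $\int_{\mathbb S}\Sigma_r$ equals $1$ on every sphere, so
$$|M-1|=\Big|\int_{\mathbb S}J_r\Big|\le\sqrt{Me}. \tag{4.1}$$

Let $W$ be the quadratic Wasserstein distance between $\hat\rho\,d\omega$ and $d\omega$. We use the following standard facts, see [5] and [21, Chapters 10, 11, 14 and 22].

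* There is a semiconcave, $\pi$-Lipschitz function $\zeta$ on $\mathbb S$ such that $\mathcal T(y)=\exp_y(-\nabla_\omega\zeta(y))$ pushes $\hat\rho\,d\omega$ to $d\omega$, and $\int|\nabla_\omega\zeta|^2\hat\rho=W^2$.
* The functions $\zeta_t(x)=\max_y\{\zeta(y)-\operatorname{dist}(x,y)^2/(2t)\}$, with $\zeta_0=\zeta$, are jointly Lipschitz and $\pi$-Lipschitz in $x$. They satisfy $\partial_t\zeta_t=\frac12|\nabla_\omega\zeta_t|^2$ almost everywhere.
* For almost every $y$, we have $\zeta(y)=\zeta_1(\mathcal Ty)+\frac12|\nabla_\omega\zeta(y)|^2$ and $|\nabla_\omega\zeta_1(\mathcal Ty)|=|\nabla_\omega\zeta(y)|$.
* Since $\mathbb S$ has nonnegative Ricci curvature, $\hat\rho^{1/n}=(\det d\mathcal T)^{1/n}\le1-\frac1n\Delta_\omega\zeta$ almost everywhere. Here $\Delta_\omega\zeta$ is the pointwise Laplacian, which dominates the distributional one.

Normalize $\zeta$ by $\int\zeta_1=0$. The third fact and the Poincaré inequality for $\zeta_1$ give
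$$\int\zeta\hat\rho=\tfrac12W^2,\qquad\int\zeta^2\hat\rho\le C_dW^2. \tag{4.2}$$

*A bound for $W$.* For $r\le s\le R$ put $t(s)=1-\sqrt{r/s}$, $X(s,\cdot)=\zeta_{t(s)}$ and $g=|\nabla_\omega X|\le\pi$. We have $t'(s)\le1/(2s)$ and $s^2t'(s)=\frac12\sqrt{rs}$. Therefore
$$\Sigma\cdot\nabla X\ge\frac{t'}2\rho g^2-\frac2s|J|g\ge-\frac{4|J|^2}{\sqrt{rs}\,\rho}.$$
Since $X(R,\cdot)\le\zeta_1$ and $\Sigma_r=1$ at $s=R$, the divergence theorem gives $\int_{\mathbb S}\zeta\,\Sigma_r(r,\cdot)\le4B(r)$. By (4.2),
$$\tfrac12MW^2=\int\zeta\Sigma_r-\int\zeta J_r\le4B+C_d\sqrt{MW^2e}.$$
Hence
$$MW^2\le C_d(B+e). \tag{4.3}$$

*A bound for $\hat\rho-1$.* Let $\mathcal F(x)=\min\{|x-1|^2,|x-1|^{1+1/n}\}$. For $x\ge0$,
$$\mathcal F(x)\le C_d\big(x^{1+1/n}-1-(1+\tfrac1n)(x-1)\big).$$
By the fourth fact,
$$n\int(\hat\rho^{1+1/n}-1)\le-\int\hat\rho\,\Delta_\omega\zeta\le\int\nabla_\omega\hat\rho\cdot\nabla_\omega\zeta\le W\,r\sqrt{e/M}.$$
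Together with (4.3), this gives
$$\frac Mr\int_{\mathbb S}\mathcal F(\hat\rho)\le C_d(B+e). \tag{4.4}$$

*Conclusion.* If $M>2$, then (4.1) gives $M\le4e$. Hence
$$\int_{\mathbb S}|P||\rho-1|\le2\epsilon_0(M+1)\le12\epsilon_0e.$$

If $M\le2$, write $\rho-1=M(\hat\rho-1)+(M-1)$. The exponent conjugate to $1+1/n$ is $d$, so Young's inequality gives
$$|P||\hat\rho-1|\le\frac{\epsilon_0}r\mathcal F(\hat\rho)+C\big(rP^2+r^{d-1}|P|^d\big).$$
By (4.1), $|P||M-1|\le\epsilon_0e+CP^2$.

Using (4.4), we obtain in both cases
$$\int_{\mathbb S}|P||\rho-1|\le C_d\epsilon_0(B+e)+C\int_{\mathbb S}\big(rP^2+r^{d-1}|P|^d\big).$$
Integration in $r$ and (3.2) complete the proof. ∎

### 4.2. Proof of Proposition 3.2

Note that $\frac12\le1+4P\le\frac32$. Let $h_1$ solve the coercive problem
$$(-L+1+4P)h_1=0,\qquad h_1|_{r=1}=1,\qquad(\partial_r+1)h_1|_{r=R}=0.$$
It belongs to $W^{2,p}(Z)$ for all finite $p$. The constant $1$ is a supersolution and $e^{-2(r-1)}$ is a subsolution, so $e^{-2(r-1)}\le h_1\le1$. The function $h=e^{r-1}h_1$ satisfies $Lh-2h_r=4Ph$, and $\psi=\log h$ satisfies (3.3).

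To prove (3.4), let $h_2$ solve the same equation as $h_1$, with the boundary conditions
$$(-\partial_r+1)h_2|_{r=1}=0,\qquad(\partial_r+1)h_2|_{r=R}=2e^R/h(R,\cdot).$$
It has the same regularity. It is positive on $\overline Z$ by the maximum principle and Hopf's lemma. The function $h^*=e^{-r}h_2$ satisfies $Lh^*+2h^*_r=4Ph^*$. Put
$$\rho=hh^*,\qquad J=\tfrac12(h\nabla h^*-h^*\nabla h)=\tfrac12\nabla\rho-\rho\nabla\psi,\qquad\Sigma=\rho\,e_r+J.$$

The equations for $h$ and $h^*$ give $\operatorname{div}\Sigma=0$. The boundary conditions give $\Sigma_r=1$ at $r=R$ and $\Sigma_r=\rho(1-\frac12\psi_r)$ at $r=1$. Consequently
$$\tfrac12\rho\le\Sigma_r\le\tfrac32\rho\ \text{ at }r=1,\qquad\int_{r=1}\rho\le2. \tag{4.5}$$

Let $\mathcal E=\int_Z\rho|\nabla\psi|^2$ and $\mathcal I=\int_Z|\nabla\rho|^2/\rho$. Test $\operatorname{div}\Sigma=0$ with $\log\rho$. By (4.5),
$$\tfrac12\mathcal I=\int_Z\nabla\rho\cdot\nabla\psi+\int_{r=R}(\log\rho-\rho)+\int_{r=1}(\rho-\Sigma_r\log\rho)\le\sqrt{\mathcal I\mathcal E}+3.$$
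Thus $\mathcal I\le4\mathcal E+12$, and
$$\int_Z\frac{|J|^2+|\nabla\rho|^2}\rho\le\tfrac32\mathcal I+2\mathcal E\le8\mathcal E+18. \tag{4.6}$$

Next test $\operatorname{div}\Sigma=0$ with $\psi$, and use (3.3) multiplied by $\rho/2$. This gives
$$\int_{r=R}\psi=\int_Z\Big(\rho\psi_r+\tfrac12\nabla\rho\cdot\nabla\psi-\rho|\nabla\psi|^2\Big)=-\tfrac12\mathcal E-2\int_ZP\rho-\tfrac12\int_{r=1}\rho\psi_r .$$
By Lemma 3.1, (4.5) and (4.6),
$$\int_{r=R}\psi\le-2\int_ZP+\big(16C_d\epsilon_0-\tfrac12\big)\mathcal E+C.$$
This proves (3.4) when $\epsilon_0\le1/(32C_d)$. ∎

### 4.3. Proof of Lemma 3.5

Let $m$ be the infimum of the mean value of $|\mathsf t|^2$ on $I$, taken over all $v\in C_c^\infty(\mathbb R)$ with $0\le v\le\eta$. We show that $m=0$.

By the Born approximation, a sufficiently narrow and small nonzero bump $v_2$ in this class has $\mathsf r_2\ne0$ on $I$. Put $c=\min_I|\mathsf r_2/\mathsf t_2|^2>0$.

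Let $v_1$ be any member of the class, and put $T_i=|\mathsf t_i|^2$. For large $\ell$, the potential $v_1+v_2(\cdot-\ell)$ is also in the class. Multiplying the transfer matrices, we find that its transmission probability is
$$\frac{T_1T_2}{|1-z(k)e^{2ik\ell}|^2},\qquad|z|^2=(1-T_1)(1-T_2),$$
where $z$ is continuous and independent of $\ell$. As $\ell\to\infty$, its mean value tends to the mean value of
$$\frac{T_1T_2}{1-|z|^2}=\frac{T_1}{1+T_1(1-T_2)/T_2}\le\frac{T_1}{1+cT_1}.$$
Jensen's inequality now gives $m\le m/(1+cm)$. Hence $m=0$. ∎

### 4.4. Proof of Lemma 3.6

Fix a smooth $b\ge0$, supported in the unit disc, with integral one. Put $b_\varepsilon(y)=\varepsilon^{-2}b(y/\varepsilon)$ on $\mathbb T$. For $0\le t\le T$ define
$$g_t(y)=1+\sum_{m\in\mathbb Z^2\setminus0}\frac{t\,\hat b_\varepsilon(m)}{4\pi^2|m|^2+t}\,e^{2\pi im\cdot y}.$$
This function is smooth in $(t,y)$, and $(-\Delta+t)g_t=tb_\varepsilon$. For $t>0$ it is a regularization of the ground state of a point interaction on $\mathbb T$. Below, $c$ and $C$ depend only on $T$.

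*Estimates for $g_t$.* For $t>0$ we have $g_t=t\int_0^\infty e^{-t\tau}G_\tau*b_\varepsilon\,d\tau$, where $G_\tau$ is the heat kernel of $\mathbb T$. We know that $G_\tau\ge c$ for $\tau\ge1$, and that $G_\tau(y)\ge(4\pi e\tau)^{-1}$ for $|y|\le2\varepsilon$ and $\tau\ge\varepsilon^2$. Therefore
$$g_t\ge c\ \text{ on }\mathbb T,\qquad g_t\ge c\,t\,|\log\varepsilon|\ \text{ on the support of }b_\varepsilon. \tag{4.7}$$

Since $|\hat b_\varepsilon|\le1$, the Hausdorff–Young inequality gives
$$\|\partial_t^jg_t\|_{L^4}\le C,\qquad j=0,1,2. \tag{4.8}$$
The Fourier series of $\partial_tg_t-(g_t-1)/t$ converges absolutely, uniformly in $\varepsilon$ and $t$. With (4.7), this gives
$$|\partial_tg_t|\le Cg_t/t. \tag{4.9}$$

*The functions $q$ and $\phi$.* With $t=\lambda(s)$, put
$$q=-\frac{t\,b_\varepsilon}{g_t},\qquad\phi=\frac{g_t}{\|g_t\|_{L^2}}.$$
Note that $\|g_t\|_{L^2}\ge1$. The first equation in (3.10) holds, and (4.7) gives the first estimate in (3.11).

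For $|y|\ge\delta/2$, the heat kernel is bounded uniformly in $\tau$. Hence $g_T\le C_\delta$ on $\{|y|>\delta\}$ when $\varepsilon<\delta/2$, with $C_\delta$ independent of $T$. As $\varepsilon\to0$,
$$\|g_T\|_{L^2}^2\to\sum_{m\in\mathbb Z^2}\frac{T^2}{(4\pi^2|m|^2+T)^2},$$
and this sum is at least an absolute constant times $T$. The third estimate in (3.11) follows.

*The function $\xi$.* Let $w=\phi^2$, and let dots denote derivatives in $s$. By (4.8) and (4.9),
$$\|\dot w\|_{L^2}\le C|\dot\lambda|,\qquad\|\ddot w\|_{L^2}\le C,\qquad|\dot w|\le C\frac{|\dot\lambda|}\lambda\,w.$$
Where $\lambda=0$ we have $\dot w=0$. Since $\lambda$ is nonnegative, $\dot\lambda^2\le2\lambda\sup|\ddot\lambda|$.

As $\int\dot w=0$, there is a unique smooth function $X$ of mean zero on $\mathbb T$ such that
$$-\operatorname{div}_y(w\nabla_yX)=\dot w.$$
Then $\xi=\phi X$ satisfies the second equation in (3.10). It vanishes wherever $\dot\lambda=0$.

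By (4.7) and the Sobolev inequality, $\|X'\|_{L^4}\le C\|\phi\nabla_yX'\|_{L^2}$ for every $X'$ of mean zero. Testing the equation with $X$ gives $\|\phi\nabla_yX\|_{L^2}\le C|\dot\lambda|$. Differentiating it in $s$ and testing with $\dot X$ gives
$$\|\phi\nabla_y\dot X\|_{L^2}\le C\|\ddot w\|_{L^2}+\Big\|\frac{\dot w}w\Big\|_{L^\infty}\|\phi\nabla_yX\|_{L^2}\le C.$$
Finally,
$$\|\dot\xi\|_{L^2}\le\|\dot\phi\|_{L^4}\|X\|_{L^4}+\|\phi\|_{L^4}\|\dot X\|_{L^4}\le C.$$
This is the second estimate in (3.11). ∎

## References

[1] S. Agmon, *Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations*, Princeton University Press, 1982.

[2] S. Albeverio, F. Gesztesy, R. Høegh-Krohn and H. Holden, *Solvable Models in Quantum Mechanics*, 2nd ed., AMS Chelsea, 2005.

[3] S. Becker and M. Yang, Lenses make many points: Pure point spectrum disproves Simon's $L^2$ conjecture, arXiv:2610.31637.

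[4] E. Cinti and F. Otto, Interpolation inequalities in pattern formation, *J. Funct. Anal.* 271 (2016).

[5] D. Cordero-Erausquin, R. J. McCann and M. Schmuckenschläger, A Riemannian interpolation inequality à la Borell, Brascamp and Lieb, *Invent. Math.* 146 (2001).

[6] P. Deift and R. Killip, On the absolutely continuous spectrum of one-dimensional Schrödinger operators with square summable potentials, *Comm. Math. Phys.* 203 (1999).

[7] S. A. Denisov, Absolutely continuous spectrum of multidimensional Schrödinger operator, arXiv:math/0408376.

[8] S. A. Denisov, Itô's diffusion in multidimensional scattering with sign-indefinite potentials, arXiv:1106.2155.

[9] S. Denisov and S. Kupin, Itô diffusions, modified capacity and harmonic measure. Applications to Schrödinger operators, arXiv:1012.3785.

[10] A. D. Ionescu and W. Schlag, Agmon–Kato–Kuroda theorems for a large class of perturbations, *Duke Math. J.* 131 (2006).

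[11] T. Kato, On the adiabatic theorem of quantum mechanics, *J. Phys. Soc. Japan* 5 (1950).

[12] P. Koosis, *Introduction to $H_p$ Spaces*, 2nd ed., Cambridge University Press, 1998.

[13] S. T. Kuroda, On the existence and the unitary property of the scattering operator, *Nuovo Cimento* 12 (1959).

[14] A. Laptev, S. Naboko and O. Safronov, A Szegő condition for a multidimensional Schrödinger operator, *J. Funct. Anal.* 219 (2005).

[15] F. Otto and C. Villani, Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality, *J. Funct. Anal.* 173 (2000).

[16] M. Reed and B. Simon, *Methods of Modern Mathematical Physics III: Scattering Theory*, Academic Press, 1979.

[17] O. Safronov, The rate of accumulation of negative eigenvalues to zero and the absolutely continuous spectrum, arXiv:2208.09039.

[18] B. Simon, The bound state of weakly coupled Schrödinger operators in one and two dimensions, *Ann. Physics* 97 (1976).

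[19] B. Simon, Operators with singular continuous spectrum. I. General operators, *Ann. of Math.* 141 (1995).

[20] B. Simon, Schrödinger operators in the twenty-first century, in *Mathematical Physics 2000*, Imperial College Press, 2000.

[21] C. Villani, *Optimal Transport: Old and New*, Springer, 2009.
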